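# Analytic wall-crossing structures are resurgent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Soibelman conjectured that the formal series attached to analytic stability data on the Lie algebra of vector fields on a torus are resurgent. We prove this conjecture, with no finiteness or genericity assumption, and extend it to coupled 2d‑4d wall-crossing. The singularities of the Borel transform are logarithmic on every sheet. The series are laterally Borel summable in every direction, and their alien derivatives are given by the stability data. We also determine when analyticity is equivalent to exponential bounds on the invariants.

## 1. Introduction

Stability data on the Lie algebra of vector fields on a torus consist of a central charge $Z$ and homogeneous vector fields $a(\gamma)$. They attach a formal automorphism $A_V$ of the torus to each sector $V\subset\mathbb C$. When these automorphisms converge, the data are called *analytic*. Kontsevich and Soibelman conjugate the $A_V$ by $e^{-Z/t}$ and use them to glue a nonlinear fibre bundle over a disc in the $t$-plane. The bundle has a canonical formal trivialization at $t=0$.

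**Conjecture** ([KS, Conjecture 4.2.1]). *For every germ $s$ of an analytic section and every character $x^\gamma$ of the torus, the Taylor series of $x^\gamma(s(t))$ in this trivialization is resurgent.*

**Previous results.**

- Kontsevich and Soibelman showed that the conjecture agrees with Écalle–Voronin theory, with Voros resurgence and with the theory of exponential integrals [KS, KS2]. In these examples a functional equation, a differential equation or an integral representation is available.
- For *uncoupled* data the gluing problem is abelian, and it has been solved explicitly in many cases [Br, Bar]. These include an example with dense Stokes rays, where Borel summation was studied by Bridgeland and Tulli [BT].
- In the related setting of Joyce structures, [J] proves that the Borel transforms converge near the origin, and leaves endless continuation open.
- The relation between alien derivatives and the Kontsevich–Soibelman Lie algebra is studied for the topological string in [TS].

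To my knowledge the conjecture was open for general coupled data. There the Stokes rays may be dense, the automorphisms do not commute, and no differential equation is given.

**New results.** Theorem A proves the conjecture and describes the singularities on all sheets. Theorem B gives Borel summation and the bridge equation. Theorem C settles the suggestion in [KS, §1.1] that analyticity is equivalent to exponential bounds on $a(\gamma)$. One implication always holds. The other holds for generic Donaldson–Thomas data and fails in general.

**Method.** To construct sections and their asymptotic series, we use the approach of Fantini [F], which builds on Chan–Leung–Ma [CLM]. In it, walls are smoothed into a Maurer–Cartan element deforming a holomorphic pair, and one solves a Kuranishi fixed-point equation. Torus walls (type $K$) and linear walls (type $S$) belong to a single group.

We apply this in the $t$-plane (§4), and a similar fixed-point equation gives uniform bounds (§3). To prove resurgence, we regard *every* wall as a linear one, acting on the infinite-dimensional space of functions of the section. Below any given mass this action has finitely many terms. The continuation then follows from rotating majors, a classical device [E, CNP], and an induction on mass.

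## 2. Setting and statements

### Stability data

Let $\Gamma=\mathbb Z^n$, with the $\ell^1$-norm $|\gamma|$, and let $r\ge0$. Put
$$\mathfrak k=\mathbb C^n\times \mathrm{Mat}_r(\mathbb C),\qquad K=(\mathbb C^*)^n\times GL_r(\mathbb C).$$
We view $\mathfrak k$ as an algebra of block-diagonal matrices with the operator norm, so that $K$ is its group of units. Each $\gamma\in\Gamma$ gives a character $x^\gamma$ of $K$. Each $\xi\in\mathfrak k$ gives a left-invariant vector field, and $\xi(x^\gamma)=\langle\gamma,\xi\rangle x^\gamma$. The fields $x^\gamma\xi$ span a graded Lie algebra:
$$[x^\gamma\xi,x^{\gamma'}\xi']=x^{\gamma+\gamma'}\bigl([\xi,\xi']+\langle\gamma',\xi\rangle\xi'-\langle\gamma,\xi'\rangle\xi\bigr).$$
The case $r=0$ is that of [KS]. For $r>0$ this is the bracket of the extended tropical vertex algebra of [F], which governs 2d‑4d wall-crossing.

*Stability data* $\sigma$ consist of a homomorphism $Z:\Gamma\to\mathbb C$ and fields $a(\gamma)=x^\gamma\xi_\gamma$ for $\gamma\neq0$. The set $S=\{\gamma:\xi_\gamma\ne0\}$ must satisfy the support property
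$$|\gamma|\le C_0|Z(\gamma)|\qquad(\gamma\in S).$$
We exclude the trivial case $S=\emptyset$ and put $m=\min_S|Z|>0$.

For a word $w=(\gamma_1,\dots,\gamma_p)$ in $S$, possibly empty, put
$$a(w)=a(\gamma_1)\cdots a(\gamma_p),\qquad Z(w)=\sum Z(\gamma_i),\qquad \mu(w)=\sum|Z(\gamma_i)|.$$
Thus $a(w)$ is a differential operator on $K$. Only finitely many words have *mass* $\mu(w)\le L$. Define
$$\Omega_L=\{Z(w):\mu(w)\le L\},\qquad \mathcal D_{\omega,L}=\operatorname{span}\{a(w):Z(w)=\omega,\ \mu(w)\le L\}.$$
The set $\Omega_L$ is finite. It is empty for $L<0$ and contains $0$ for $L\ge0$.

### Sector automorphisms

A *sector* is a subset of $\mathbb C^*$ given by an interval of arguments of length less than $\pi$. Rays count as sectors. Let $\Gamma_V$ be the monoid generated by $S\cap Z^{-1}(V)$. If $V$ has angle at most $\alpha<\pi$, projection to its bisector gives
$$|\gamma|\le C_\alpha|Z(\gamma)|\quad(\gamma\in\Gamma_V),\qquad C_\alpha=C_0/\cos(\alpha/2).\tag{2.1}$$

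For a ray $\ell$ put $A_\ell=\exp\sum_{Z(\gamma)\in\ell}a(\gamma)$. Let $A_V$ be the clockwise product of the $A_\ell$ with $\ell\subset V$. It is the pullback by a formal map $k\mapsto kU_V(x(k))$, where
$$U_V=1+\sum_{\gamma\in\Gamma_V\setminus0}U_{V,\gamma}x^\gamma,\qquad U_{V,\gamma}\in\mathfrak k .$$
Series of this form make up a group under composition of the associated maps. Writing $W^\gamma$ for the scalar series $\prod_{i\le n}W_i^{\gamma_i}$, the group law is
$$U*W=W+W E_U(W),\qquad E_U(W)=\sum_{\gamma\ne0}U_\gamma x^\gamma W^\gamma.\tag{2.2}$$

A series is *$C$-bounded* if $\|U_\gamma\|\le e^{C|Z(\gamma)|}$ for all $\gamma\ne0$. By (2.1), this holds for some $C$ exactly when the coefficients grow at most exponentially, that is, when the series is convergent.

The data $\sigma$ are *analytic* if $\mathbb C^*$ is a finite disjoint union of sectors $V$ with convergent $U_V$. The definition in [KS] also allows overlapping cyclic covers. One passes to a partition by taking finitely many factors and products, which preserves convergence ([KS, §3], or Lemma 3.1 below).

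For $\theta\le\theta'<\theta+\pi$, let $A_{\theta,\theta'}=A_V$ with $V=\{\theta\le\arg<\theta'\}$, and let $A_{\theta',\theta}$ be its inverse. Then
$$A_{\theta,\theta'}=\sum_w c^{\theta,\theta'}_w\,a(w),\qquad c_\emptyset^{\theta,\theta'}=1,$$
where the letters of $w$ have central charges in $V$. For three angles in an interval of length less than $\pi$, the corresponding series satisfy
$$U_{\theta,\theta'}*U_{\theta',\theta''}=U_{\theta,\theta''}.\tag{2.3}$$
Conjugation by $e^{-Z/t}$ gives the maps
$$\varphi^t_{\theta,\theta'}(k)=k\sum_\gamma U_{\theta,\theta',\gamma}\,x^\gamma(k)\,e^{-Z(\gamma)/t}.$$

### Sections

Let $\sigma$ be analytic. Choose increasing sequences of angles $(\theta_j)$ and $(\beta_j)$ with
$$\theta_{j+N}=\theta_j+2\pi,\qquad \beta_{j+N}=\beta_j+2\pi,\qquad \theta_{j+1}-\tfrac\pi2<\beta_j<\theta_j+\tfrac\pi2 .$$
The bundle of [KS, §4.2] is obtained by regluing the trivial bundle along the rays $\arg t=\beta_j$.

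Concretely, a *section through $k_0\in K$* is a family of holomorphic maps $s_j=s_{j+N}$ into $K$, defined for small $|t|$ and $\beta_{j-1}-\varepsilon<\arg t<\beta_j+\varepsilon$, such that $s_j(t)\to k_0$ as $t\to0$ and
$$s_j(t)=\varphi^t_{\theta_j,\theta_{j+1}}\bigl(s_{j+1}(t)\bigr)\qquad\text{for }|\arg t-\beta_j|<\varepsilon.\tag{2.4}$$
By Proposition 4.1, sections exist through every point, and the $s_j$ have a common asymptotic series $\hat s(t)$. This is the Taylor series in the canonical formal trivialization. Other choices of sectors change the $s_j$ by exponentially small terms and give the same series.

Let $F$ be holomorphic near $(0,k_0)\in\mathbb C\times K$. Write
$$\hat F(t)=F(t,\hat s(t))=\sum_{p\ge0}f_pt^p,\qquad \mathcal BF(\zeta)=\sum_{p\ge0}f_p\frac{\zeta^p}{p!}.$$
The other usual form of the Borel transform is the derivative of $\mathcal BF$.

The series $\hat F$ is *resurgent* if $\mathcal BF$ converges near $0$ and is *endlessly continuable* [CNP]. This means that for each $L$ there is a finite set such that $\mathcal BF$ continues along every path from $0$ of length at most $L$ that avoids this set after leaving $0$.

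### Results

In Theorems A and B, $\sigma$ is analytic, $s$ is any section, and $F$ is as above.

**Theorem A.** *The series $\mathcal BF$ converges near $0$. Let $c$ be a rectifiable path from $0$ to $\omega$, of length at most $L$, whose interior points avoid $\Omega_L$.*

1. *If $\omega\notin\Omega_L$, then $\mathcal BF$ continues analytically along $c$.*
2. *If $\omega\in\Omega_L$ and $c$ ends with a straight segment, then $\mathcal BF$ continues along $c$ up to its endpoint. Near $\omega$ the continuation has the form*
$$\frac1{2\pi i}\,\mathcal B(DF)(\zeta-\omega)\,\log(\zeta-\omega)+(\text{a germ holomorphic at }\omega),\tag{2.5}$$
*where $D\in\mathcal D_{\omega,L}$ depends only on $\sigma$ and $c$.*

*In particular $\hat F$ is resurgent.*

The conjecture is the case $r=0$, $F=x^\gamma$.

For a ray $\ell$ and $\omega\in\ell$, let $A_{\ell,\omega}$ be the sum of the terms of $A_\ell$ with $Z(w)=\omega$. Lemma 4.2 extends a section to maps $s_\theta$, for $\theta\in\mathbb R$, defined on discs $\operatorname{Re}(e^{i\theta}/t)>R$. The map $s_{\theta_j}$ continues $s_j$.

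**Theorem B.** *Let $\ell=e^{i\theta}\mathbb R_{>0}$ be any ray. The germ $\mathcal BF$ continues along $\ell$, passing to the right of the discrete set $Z(\Gamma_\ell)\setminus0$. At a point $\omega$ of this set it has the form (2.5) with $D=A_{\ell,\omega}$. For this branch, and for $\operatorname{Re}(e^{i\theta}/t)$ large,*
$$F(t,s_\theta(t))=\frac1t\int_\ell e^{-\zeta/t}\,\mathcal BF(\zeta)\,d\zeta,$$
*and the integral converges absolutely. Écalle's alien derivatives are*
$$\Delta_\omega\hat F=\sum_{Z(\gamma)=\omega}\widehat{a(\gamma)F}.\tag{2.6}$$

**Theorem C.** *For arbitrary stability data the following are equivalent:*

- (i) *$\sigma$ is analytic;*
- (ii) *for each $\alpha<\pi$ there is $C$ such that $U_V$ and its $*$-inverse are $C$-bounded for all sectors $V$ of angle at most $\alpha$;*
- (iii) *there is $C$ such that $U_\ell$ is $C$-bounded for all rays $\ell$.*

*They are implied by*

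- (iv) *$\|\xi_\gamma\|\le e^{C|\gamma|}$ for some $C$ and all $\gamma$.*

*They imply (iv) if $\langle\gamma',\xi_\gamma\rangle=0$ whenever $\gamma,\gamma'\in S$ have central charges on the same ray. They do not imply (iv) in general.*

For Donaldson–Thomas data, the extra condition is the usual genericity condition that active classes on one ray have zero skew pairing.

Two ingredients of Theorem C have precedents. Convergence of individual factors is proved in [KS], and for Hamiltonian data the implication (iv)⇒(i) is essentially in [Br]. We need the uniform statement (ii).

## 3. Proof of Theorem C

For a real linear form $\lambda$ on $\Gamma$ put
$$\|U\|_\lambda=\sum_\gamma\|U_\gamma\|e^{-\lambda(\gamma)},\qquad \nu_\lambda(U)=\sum_{\gamma\ne0}4^{|\gamma|}\|U_\gamma\|e^{-\lambda(\gamma)}.$$
The first expression is a Banach algebra norm. Let $\mathbb B$ be the ball $\|W-1\|_\lambda\le\frac12$ in the series with constant term $1$.

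For $W,W'\in\mathbb B$ we have $\|W_i^{\pm1}\|_\lambda\le2$, and so $\|W^\gamma\|_\lambda\le2^{|\gamma|}$. Telescoping gives
$$\|W^\gamma-W'^\gamma\|_\lambda\le|\gamma|2^{|\gamma|+1}\|W-W'\|_\lambda\le4^{|\gamma|}\|W-W'\|_\lambda .$$
Therefore
$$\begin{aligned}\|WE_U(W)\|_\lambda&\le\tfrac32\nu_\lambda(U),\\ \|WE_U(W)-W'E_U(W')\|_\lambda&\le\tfrac52\nu_\lambda(U)\|W-W'\|_\lambda.\end{aligned}\tag{3.1}$$

Fix $\alpha<\pi$ and $C$. For a sector $V$ of angle at most $\alpha$ with bisector $\theta$, take $\lambda=Q\operatorname{Re}(e^{-i\theta}Z)$. By (2.1), we can choose $Q$ independently of $V$ so that
$$\sum_{\gamma\in\Gamma_V\setminus0}4^{|\gamma|}e^{C|Z(\gamma)|-\lambda(\gamma)}\le\tfrac14.\tag{3.2}$$
Every $C$-bounded series supported in $\Gamma_V$ then has $\nu_\lambda\le\frac14$. Conversely, $\|U-1\|_\lambda\le1$ implies that $U$ is $Q$-bounded.

**Lemma 3.1.** *There is $C'$, independent of $V$, with the following property. If $U,W$ are $C$-bounded and supported in $\Gamma_V$, then $U*W$ and the $*$-inverse of $U$ are $C'$-bounded. If moreover $V=V'\sqcup V''$ and $U=U'*U''$, with factors supported in $\Gamma_{V'}$ and $\Gamma_{V''}$, then both factors are $C'$-bounded.*

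*Proof.* By (2.2) and (3.1), $\|U*W-1\|_\lambda\le\frac14+\frac38$. This handles products.

For a factorization, let $Y$ be the $*$-inverse of $U''$. Let $\Pi$ be the projection onto the monomials in $\Gamma_{V''}\setminus0$. Since $\Gamma_{V'}\cap\Gamma_{V''}=\{0\}$, the identity $U*Y=U'$ reads
$$Y=1-\Pi\bigl(YE_U(Y)\bigr),\qquad U'=1+(1-\Pi)\bigl(YE_U(Y)\bigr).$$
The first equation has a unique formal solution, by induction on $\lambda(\gamma)$. By (3.1), its right side is a contraction of $\mathbb B$. Hence $Y$ and $U'$ lie in $\mathbb B$ and are $Q$-bounded.

The case $V'=\emptyset$ handles inverses. Applying that case to $Y$ bounds $U''$. ∎

**(i)⇒(ii).** Intersect $V$ with the sectors of the given partition. The series of each piece is obtained from one of finitely many convergent series by taking factors at most twice. The series $U_V$ is a product of boundedly many such pieces, so Lemma 3.1 applies. Clearly (ii) implies (i) and (iii).

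**(iii)⇒(ii).** Consider a finite ordered product $W_p=U_{\ell_p}*W_{p-1}$, with $W_0=1$, over distinct rays in $V$. The supports of the $U_{\ell_p}-1$ are disjoint, so (3.2) gives $\sum_p\nu_\lambda(U_{\ell_p})\le\frac14$. By (3.1) and induction,
$$\|W_p-1\|_\lambda\le\tfrac32\sum_{q\le p}\nu_\lambda(U_{\ell_q})\le\tfrac38 .$$
Each coefficient of $U_V$ is a coefficient of such a product. So $U_V$ is $Q$-bounded, and Lemma 3.1 bounds its inverse.

**(iv)⇒(iii).** Put $\Xi=\sum_{Z(\gamma)\in\ell}\xi_\gamma x^\gamma$. After enlarging $C$, this series is $C$-bounded for all $\ell$. We have $U_\ell=Y(1)$, where $Y$ is the unique formal solution of the flow equation
$$Y(\tau)=1+\int_0^\tau Y(\tau')E_\Xi(Y(\tau'))\,d\tau' .$$
By (3.1), the right side is a contraction on continuous maps $[0,1]\to\mathbb B$. So $U_\ell$ is $Q$-bounded.

**The converse.** Under the extra condition, $Y(\tau)=\exp(\tau\Xi)$ satisfies $Y^\gamma=1$ for every $\gamma$ occurring in $\Xi$. It therefore solves the flow equation. Hence $\Xi$ is the ordinary logarithm of $U_\ell$ in the Banach algebra. Under (iii) this gives $\|\Xi\|_\lambda\le\log\frac43<1$ for every $\ell$, and (iv) follows.

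For a counterexample in general, take $n=1$, $r=0$ and $Z(\gamma)=\gamma$. Let the only nontrivial ray automorphism be $x\mapsto x+x^2$, on $\mathbb R_{>0}$. These data are analytic. The field $\sum a(\gamma)$ is the formal infinitesimal generator of $x+x^2$. It diverges, because a nonlinear entire function tangent to the identity does not embed in a holomorphic flow near the fixed point [Sz, Bak]. ∎

## 4. Sections

From now on $\sigma$ is analytic and $u=1/t$. Shrink $\varepsilon$ so that the wedges $|\arg t-\beta_j|<\varepsilon$ are disjoint, and so that for some $b<\pi/2$ we have $|\arg t-\theta_j|\le b$ on the domain of each $s_j$. Put $\alpha=\pi/2+b$. Note that $\theta_{j+1}-\theta_j\le2b<\alpha$.

For $0<|\theta-\theta'|\le\alpha$ put
$$\rho(u)=\min\bigl(\operatorname{Re}(e^{i\theta}u),\operatorname{Re}(e^{i\theta'}u)\bigr).$$
Write $Z(\gamma)=ye^{i\theta}+y'e^{i\theta'}$ and let $h(\gamma)=y+y'$, a linear form on $\Gamma$. If $Z(\gamma)$ lies between the two rays and $\rho(u)\ge0$, then
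$$h(\gamma)\ge|Z(\gamma)|,\qquad \operatorname{Re}(Z(\gamma)u)\ge h(\gamma)\rho(u).\tag{4.1}$$

Let $k$ range over a compact subset of $K$. By Theorem C(ii) and (2.1), there are $R_0,c_0>0$, independent of $\theta,\theta'$, such that
$$\sum_{\gamma\neq0}4^{|\gamma|}\|U_{\theta,\theta',\gamma}\|\,|x^\gamma(k)|\,e^{-\rho|Z(\gamma)|}\le e^{-c_0\rho}\le\tfrac12\qquad(\rho\ge R_0).\tag{4.2}$$
So $\varphi^t_{\theta,\theta'}(k)$ converges for $\rho(u)\ge R_0$, and it equals $k+O(e^{-c_0\rho(u)})$.

Now take three angles pairwise within $\alpha$, each satisfying $\operatorname{Re}(e^{i\vartheta}u)\ge R_0$. Apply (3.1) with $\lambda(\gamma)=\operatorname{Re}(Z(\gamma)u)-\log|x^\gamma(k)|$. It shows that the substitution in (2.3) converges absolutely. Hence
$$\varphi^t_{\theta,\theta'}\bigl(\varphi^t_{\theta',\theta''}(k)\bigr)=\varphi^t_{\theta,\theta''}(k).\tag{4.3}$$

**Proposition 4.1.** *There is a section through every $k_0\in K$. For any section, the $s_j$ have a common asymptotic series.*

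*Proof.* On the wedge around $\beta_j$ put $J_j(t,k)=\varphi^t_{\theta_j,\theta_{j+1}}(k)-k$. This is exponentially small as $t\to0$, uniformly for $k$ near $k_0$.

Let $\chi_j$ be a smooth function of $\arg t$ that equals $1$ below $\beta_j-\varepsilon/2$ and $0$ above $\beta_j+\varepsilon/2$. For small $t$, the map $k\mapsto k+\chi_jJ_j(t,k)$ has an inverse $\Psi_j(t,\cdot)$ on a fixed ball around $k_0$. Define
$$\Phi(t,v)=\sum_j\frac{\partial\chi_j}{\partial\bar t}\,J_j\bigl(t,\Psi_j(t,v)\bigr),$$
with each summand extended by zero. Then $\Phi\,d\bar t$ is the Maurer–Cartan element of the smoothed walls. Both $\Phi$ and $\partial_v\Phi$ are $O(|t|^p)$ for every $p$.

Given a family satisfying (2.4), put $v=s_{j+1}+\chi_jJ_j(t,s_{j+1})$ on the $j$-th wedge, and $v=s_j$ between wedges $j-1$ and $j$. The family can be recovered from $v$ by means of the $\Psi_j$. On a wedge,
$$\partial_{\bar t}v=(1+\chi_j\partial_kJ_j)\,\partial_{\bar t}s_{j+1}+\Phi(t,v).$$
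So sections correspond to continuous maps $v$, smooth for $t\neq0$, with $v(0)=k_0$ and $\partial_{\bar t}v=\Phi(t,v)$.

On a small disc use the homotopy operator
$$\mathbf Hf(t)=\frac1\pi\iint_{|\tau|<\delta}f(\tau)\Bigl(\frac1{t-\tau}+\frac1\tau\Bigr)\,dA(\tau).$$
It satisfies $\partial_{\bar t}\mathbf Hf=f$, $\mathbf Hf(0)=0$ and $\|\mathbf Hf\|_\infty\le4\delta\|f\|_\infty$. The equation for $v$ becomes the Kuranishi equation
$$v=v_0+\mathbf H\,\Phi(\cdot,v),\qquad v_0\text{ holomorphic},\quad v_0(0)=k_0 .$$
For $v_0=k_0$ and small $\delta$, the right side is a contraction of a ball in the supremum norm. Its fixed point is smooth for $t\ne0$ by elliptic regularity. This proves existence.

For any section, insert
$$\frac1{t-\tau}+\frac1\tau=-\sum_{q=1}^{p-1}\frac{t^q}{\tau^{q+1}}+\frac{t^p}{\tau^p(t-\tau)}$$
into the Kuranishi equation. Since $\tau^{-p}\Phi$ is bounded for every $p$, the map $v$ has an asymptotic series in $t$. Each $s_j-v$ is exponentially small. ∎

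**Lemma 4.2.** *For large $R$ there are holomorphic maps $s_\theta=s_{\theta+2\pi}$ on the half-planes $\mathbb H_\theta=\{u:\operatorname{Re}(e^{i\theta}u)>R\}$ such that*
$$s_\theta=\varphi^t_{\theta,\theta'}(s_{\theta'})\quad\text{on }\mathbb H_\theta\cap\mathbb H_{\theta'}\qquad(|\theta-\theta'|\le\alpha).$$
*The map $s_{\theta_j}$ continues $s_j$. Each $s_\theta$ has asymptotic series $\hat s$ on closed subsectors. By enlarging $R$, all the $s_\theta$ can be made to take values in a given neighbourhood of $k_0$.*

*Proof.* Given $u\in\mathbb H_\theta$, take the value of $\arg t$ within $\pi/2$ of $\theta$. Choose $j$ with $\beta_{j-1}-\varepsilon<\arg t<\beta_j+\varepsilon$. Then $|\theta-\theta_j|\le\alpha$ and $\operatorname{Re}(e^{i\theta_j}u)\ge|u|\cos b$. For $R\cos b\geq R_0$ and $R$ large we may therefore set
$$s_\theta(t)=\varphi^t_{\theta,\theta_j}(s_j(t)).$$
By (2.4) and (4.3), this does not depend on $j$. On $\mathbb H_\theta\cap\mathbb H_{\theta'}$ the same $j$ serves for both angles, so (4.3) gives the displayed relation. The remaining claims follow from (4.2). ∎

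Fix an open neighbourhood $\mathcal U$ of $(0,k_0)$, and let $\mathcal O$ be the ring of holomorphic functions on it. The operators $a(w)$ preserve $\mathcal O$.

Choose a compact neighbourhood $\mathcal U_0$ of $(0,k_0)$ and $\delta>0$ so that $(t,k(1+X))\in\mathcal U$ whenever $(t,k)\in\mathcal U_0$ and the entries of $X\in\mathfrak k$ have modulus at most $2\delta$. Fix $R$ so large that $(t,s_\theta(t))\in\mathcal U_0$ on every $\mathbb H_\theta$, and that the sum in (4.2) is at most $\delta$ on $\mathcal U_0$ when $\rho=R$.

For every $F\in\mathcal O$, the function
$$F_\theta(u)=F(t,s_\theta(t))$$
is then bounded and holomorphic on $\mathbb H_\theta$. The next lemma is the linear form of wall-crossing.

**Lemma 4.3.** *Let $F\in\mathcal O$, $|\theta-\theta'|\le\alpha$ and $M>0$. On $\mathbb H_\theta\cap\mathbb H_{\theta'}$,*
$$F_\theta(u)=\sum_{|Z(w)|\le M}c_w^{\theta,\theta'}e^{-Z(w)u}\,(a(w)F)_{\theta'}(u)+O\bigl(e^{-M\rho(u)}\bigr).$$
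*The sum is finite.*

*Proof.* We may assume $\theta\ne\theta'$. The sum is finite because $\mu(w)\le|Z(w)|/\cos(\alpha/2)$.

Let $A_\gamma$ be the part of $A_{\theta,\theta'}$ of degree $\gamma$. With formal variables $z^\gamma$,
$$\sum_\gamma(A_\gamma F)(t,k)\,z^\gamma=F\bigl(t,k(1+X)\bigr),\qquad X=\sum_{\gamma\ne0}U_{\theta,\theta',\gamma}\,x^\gamma(k)\,z^\gamma .$$
By (4.1) and the choice of $R$, each entry of $X$ has $\|\cdot\|_{Rh}$-norm at most $\delta$. By Cauchy's estimates, the Taylor coefficients of order $p$ of the right side, as a function of $X$, are $O((2\delta)^{-p})$ uniformly on $\mathcal U_0$. Hence
$$\sum_\gamma|(A_\gamma F)(t,k)|\,e^{-Rh(\gamma)}\le C_F\qquad\text{on }\mathcal U_0 .$$
We may therefore substitute $z^\gamma=e^{-Z(\gamma)u}$ and $k=s_{\theta'}(t)$. The result is $F_\theta(u)$. By (4.1), the terms with $|Z(\gamma)|>M$ contribute at most $C_Fe^{-M(\rho(u)-R)}$. ∎

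## 5. Majors

For $F\in\mathcal O$ define
$$I_\theta F(\zeta)=\frac1{2\pi i}\int_{\infty e^{-i\theta}}^{3Re^{-i\theta}}F_\theta(u)\,e^{\zeta u}\,\frac{du}u .$$
This function is holomorphic on the half-plane $P_\theta=\{\operatorname{Re}(\zeta e^{-i\theta})<0\}$.

**Lemma 5.1 (rotation).** *Let $|\theta-\theta'|\le\pi/3$ and $M>0$. There is a function $g$, holomorphic on the disc $|\zeta|<M/2$, such that*
$$I_\theta F(\zeta)=\sum_{|Z(w)|\le M}c_w^{\theta,\theta'}\,I_{\theta'}(a(w)F)\bigl(\zeta-Z(w)\bigr)+g(\zeta)\tag{5.1}$$
*on the part of this disc lying in $P_\theta\cap P_{\theta'}$. Every term of the sum is holomorphic on $P_{\theta'}$.*

*Proof.* The region $|u|\ge3R$ between the directions $-\theta$ and $-\theta'$ lies in $\mathbb H_\theta$. For $\zeta\in P_\theta\cap P_{\theta'}$ the integrand of $I_\theta F$ decays exponentially there. So we can move the contour to the ray of direction $-\theta'$. The connecting arc contributes an entire function.

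On the new ray $\rho(u)\ge|u|/2$, and we insert Lemma 4.3. The remainder integrates to a function holomorphic for $|\zeta|<M/2$. The other terms give the sum in (5.1). They converge on $P_{\theta'}$ because $\operatorname{Re}(Z(w)e^{-i\theta'})\ge0$. ∎

**Lemma 5.2.** *The series $\mathcal BF$ converges for $|\zeta|<m/4$, and*
$$I_\theta F(\zeta)-\frac1{2\pi i}\,\mathcal BF(\zeta)\log\zeta$$
*extends holomorphically to that disc.*

*Proof.* Put $\vartheta_j=\theta+j\pi/3$ and apply Lemma 5.1 with $M=m/2$. Only the empty word occurs. So $g_j=I_{\vartheta_j}F-I_{\vartheta_{j+1}}F$ extends holomorphically to $|\zeta|<m/4$. It follows that $I_\theta F$ continues around $0$ in the punctured disc. After one counterclockwise turn it increases by $g=g_0+\dots+g_5$.

The proof of Lemma 5.1 gives, with $R'=3R$,
$$2\pi i\,g(\zeta)=\oint_{|u|=R'}f(u)e^{\zeta u}\frac{du}u+\sum_{j=0}^5\int_{\infty e^{-i\vartheta_{j+1}}}^{R'e^{-i\vartheta_{j+1}}}\bigl(F_{\vartheta_j}-F_{\vartheta_{j+1}}\bigr)e^{\zeta u}\frac{du}u .$$
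Here the circle is counterclockwise, and $f=F_{\vartheta_j}$ for $-\vartheta_{j+1}<\arg u<-\vartheta_j$. By Cauchy's theorem on the six annular sectors, the right side does not depend on $R'\ge3R$.

Differentiate $p$ times at $\zeta=0$ and let $R'\to\infty$. The ray integrals tend to zero, since their integrands decay exponentially. On the circle,
$$f(u)=\sum_{q\le p}f_qu^{-q}+O(|u|^{-p-1}).$$
Hence $g^{(p)}(0)=f_p$, which says that $g=\mathcal BF$.

The function in the statement is therefore single-valued on the punctured disc. Since $F_{\vartheta_j}$ is bounded, $I_{\vartheta_j}F=O(\log(1/|\zeta|))$ as $\zeta\to0$ with $|\arg(-\zeta)-\vartheta_j|\le\pi/3$. So the singularity at $0$ is removable. ∎

## 6. Proof of Theorem A

As $\zeta$ moves along a path, we keep the direction of each major pointing from $\zeta$ towards its centre. Each rotation creates new majors, whose centres are farther from $\zeta$ by almost the mass of a word. A path of finite length can therefore see only finitely many generations of them.

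Fix $0<\eta\le\pi/3$ and put $\kappa=\cos\eta$. Let $c:[0,d]\to\mathbb C$, with $d>0$, be a path parametrized by arc length. Call it *$L$-admissible* if:

- $c(\tau)\notin\Omega_L$ for $\tau<d$;
- $c$ ends with a straight segment whenever $c(d)\in\Omega_L$.

**Proposition 6.1.** *Let $L\in\mathbb R$, and let $c$ be $L$-admissible with endpoint $\omega$. Suppose that*
$$c(0)\ne0,\qquad|\arg(-c(0))-\theta|\le\eta,\qquad d-\kappa|c(0)|\le\kappa^2L .$$
*Then there is $D\in\mathcal D_{\omega,L}$ such that, for all $F\in\mathcal O$, the function $I_\theta F$ continues along $c|_{[0,d)}$ and has the form (2.5) near $\omega$. The operator $D$ does not depend on the section.*

If $\omega\notin\Omega_L$, then $D=0$ and the continuation is holomorphic at $\omega$.

*Proof.* We use induction on the least integer $q\ge0$ with $L<qm$.

If $L<0$, then $d<\kappa|c(0)|\le\operatorname{dist}(c(0),\partial P_\theta)$. The whole path lies in $P_\theta$, and we take $D=0$.

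Let $L\ge0$. Since $0\in\Omega_L$, we have $c(\tau)\ne0$ for $\tau<d$. Choose a continuous branch $\vartheta(\tau)$ of $\arg(-c(\tau))$ with $|\vartheta(0)-\theta|\le\eta$. It extends continuously to $\tau=d$, because it is eventually constant if $c(d)=0$.

Choose $0=\tau_0<\dots<\tau_p<\tau_{p+1}=d$ such that $\vartheta$ varies by at most $\eta$ on each interval. Put $\vartheta_j=\vartheta(\tau_j)$ and $\vartheta_{-1}=\theta$. Then
$$c([\tau_j,\tau_{j+1}])\setminus\{0\}\subset P_{\vartheta_j},\qquad c(\tau_j)\in P_{\vartheta_{j-1}}\cap P_{\vartheta_j}\qquad(0\le j\le p).$$

Take $M>2\max|c|$. Near $c(\tau_j)$, Lemma 5.1 gives
$$I_{\vartheta_{j-1}}F(\zeta)=I_{\vartheta_j}F(\zeta)+\sum_{w\ne\emptyset}c_w^{\vartheta_{j-1},\vartheta_j}\,I_{\vartheta_j}(a(w)F)\bigl(\zeta-Z(w)\bigr)+g_j(\zeta).\tag{6.1}$$
The sum is finite, and $g_j$ is holomorphic on a disc containing the whole path.

We claim that each term with $w\ne\emptyset$ continues along the entire rest of $c$. Put
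$$c'=c|_{[\tau_j,d]}-Z(w),\qquad L'=L-\mu(w)\le L-m,$$
and let $\zeta'=c(\tau_j)-Z(w)$ be the starting point of $c'$. We check the hypotheses for $(c',\vartheta_j,L')$.

- We have $Z(w)+\Omega_{L'}\subset\Omega_L$, so $c'$ is $L'$-admissible.
- The number $-c(\tau_j)$ has argument $\vartheta_j$, and the central charge of every letter of $w$ has argument within $\eta$ of $\vartheta_j$. Hence $\zeta'\ne0$ and $|\arg(-\zeta')-\vartheta_j|\le\eta$.
- Projection to the direction $\vartheta_j$ gives $|\zeta'|\ge|c(\tau_j)|+\kappa\mu(w)$. Also $\kappa|c(0)|\le\kappa|c(\tau_j)|+\tau_j$. Therefore
$$(d-\tau_j)-\kappa|\zeta'|\le d-\kappa|c(0)|-\kappa^2\mu(w)\le\kappa^2L' .$$

Apply the induction hypothesis to $a(w)F\in\mathcal O$. The term continues along $c|_{[\tau_j,d)}$, and near $\omega$ it has the form (2.5) with an operator in
$$\mathcal D_{\omega-Z(w),L'}\,a(w)\subset\mathcal D_{\omega,L}.$$

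The first term on the right of (6.1) is holomorphic along $c$ up to time $\tau_{j+1}$, where we apply (6.1) again. After the last step, the only term not yet treated is $I_{\vartheta_p}F$. If $\omega\ne0$, it is holomorphic at $\omega$. If $\omega=0$, it has the form (2.5) with the operator $1\in\mathcal D_{0,L}$, by Lemma 5.2.

Adding these finitely many contributions proves the proposition. A change of branch of the logarithm affects only the holomorphic part of (2.5), and none of our choices involved $F$ or $s$. ∎

*Proof of Theorem A.* Choose $\mathcal U$ so that $F\in\mathcal O$. Convergence near $0$ is Lemma 5.2.

Choose $L'>L$ so that no word has mass in $(L,L']$. Then $\Omega_{L'}=\Omega_L$ and $\mathcal D_{\omega,L'}=\mathcal D_{\omega,L}$. Choose $\eta$ so that $\kappa^2L'>L$.

Parametrize $c$ by arc length, and let $\zeta_0=c(\tau_0)$ with $\tau_0>0$ so small that
$$\tau_0<m/4,\qquad L+2\pi\tau_0\le\kappa^2L'.$$
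Put $\theta=\arg(-\zeta_0)$. Let $c_1$ be the part of $c$ after $\zeta_0$. Let $c_2$ be the counterclockwise circle about $0$ through $\zeta_0$, followed by $c_1$.

Both paths satisfy the hypotheses of Proposition 6.1 with $L'$. By Lemma 5.2, the germ of $\mathcal BF$ at $\zeta_0$ is the change of $I_\theta F$ around the circle. So $\mathcal BF$ continues along $c$ as the difference of the continuations of $I_\theta F$ along $c_2$ and $c_1$. Both assertions follow. ∎

## 7. Proof of Theorem B

After rotating $t$ and $Z$ together, we may assume $\theta=0$.

The function $F_0(u)/u$ belongs to the Hardy space $H^2$ of the half-plane $\operatorname{Re}u>3R$. By the Paley–Wiener theorem,
$$F_0(u)=u\int_0^\infty e^{-\zeta u}G(\zeta)\,d\zeta\qquad(\operatorname{Re}u>3R),$$
where $e^{-3R\zeta}G\in L^2(\mathbb R)$ and $G=0$ on $\mathbb R_{<0}$. The integral converges absolutely by the Cauchy–Schwarz inequality. It remains to identify $G$.

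By Fourier inversion, $G$ is the sum of the $L^2_{\mathrm{loc}}$ boundary values of
$$G_-(\zeta)=\frac1{2\pi i}\int_{3R-i\infty}^{3R}F_0(u)e^{\zeta u}\frac{du}u\qquad(\operatorname{Im}\zeta<0),$$
$$G_+(\zeta)=\frac1{2\pi i}\int_{3R}^{3R+i\infty}F_0(u)e^{\zeta u}\frac{du}u\qquad(\operatorname{Im}\zeta>0).$$

**Expansion in majors.** Up to an entire function, the integral defining $G_-$ may end at $u_*=3R-3Ri$. Its contour then lies in the quadrant $\mathbb H_0\cap\mathbb H_{\pi/2}$. Insert Lemma 4.3 with $\theta'=\pi/2$, and suppose at first that $\operatorname{Re}\zeta<0$ as well.

In the integral of the remainder, rotate the contour to $u_*+e^{-i\pi/4}\mathbb R_{\ge0}$. There the remainder is $O(e^{-M|u|/\sqrt2})$, so this integral is holomorphic for $|\zeta|<M/2$. In each of the other terms, translate the contour to the imaginary axis. This changes the integral by an entire function.

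The same argument applies to $G_+$ with $\theta'=-\pi/2$. On the lower and upper half-discs respectively, modulo functions holomorphic on $|\zeta|<M/2$, we obtain
$$G_-(\zeta)\equiv\sum_{|Z(w)|\le M}c_w^{0,\pi/2}\,I_{\pi/2}(a(w)F)(\zeta-Z(w)),$$
$$G_+(\zeta)\equiv-\sum_{|Z(w)|\le M}c_w^{0,-\pi/2}\,I_{-\pi/2}(a(w)F)(\zeta-Z(w)).$$

**Behaviour on the real axis.** Terms with $Z(w)\notin\mathbb R$ are holomorphic across $\mathbb R$. The letters in the second sum have arguments in $[-\pi/2,0)$, so only the empty word has real $Z(w)$. The letters in the first sum have arguments in $[0,\pi/2)$, so the words with real $Z(w)$ are those that make up $A_\ell$.

By Lemma 5.1, with rotations through $\pm\pi/3$, every major $I_{\pm\pi/2}(a(w)F)$ continues across $\mathbb R\setminus\{0\}$. Its behaviour at $0$ is given by Lemma 5.2. Since $M$ is arbitrary, we conclude:

- $G_+$ continues across $\mathbb R\setminus\{0\}$.
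- $G_-$ continues across $\mathbb R\setminus Z(\Gamma_\ell)$. At $\omega\in Z(\Gamma_\ell)\setminus0$ it has the form (2.5) with $D=A_{\ell,\omega}$.
- Near $0$ we have $G_\mp=\pm\frac1{2\pi i}\mathcal BF\,\log\zeta+g_\mp$, with $g_\mp$ holomorphic.

In the last formula take $\arg\zeta\in[0,\pi]$ for $G_+$ and $\arg\zeta\in[\pi,2\pi]$ for $G_-$. The logarithms then cancel on the negative axis. Since $G=0$ there, we get $g_++g_-=0$. On the positive axis the logarithms differ by $2\pi i$, so $G=\mathcal BF$ near $0$.

Thus $G=G_-+G_+$ is the continuation of $\mathcal BF$ that passes below the points of $Z(\Gamma_\ell)\setminus0$, that is, to their right. This proves the assertions on continuation and summation.

**Alien derivatives.** In the notation of [MS], the form of the singularity at $\omega$ says that
$$\Delta_\omega^+\hat F=\widehat{A_{\ell,\omega}F}.$$
This holds for all $F\in\mathcal O$, so it can be iterated. The $\Delta_\omega$ are the homogeneous components of $\log(1+\sum_{\omega\in\ell}\Delta^+_\omega)$. Since $\log A_\ell=\sum_{Z(\gamma)\in\ell}a(\gamma)$, formula (2.6) follows. ∎

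## 8. Consequences

**The series determine the stability data.** Apply (2.6) to the matrix entries of $k$. The constant term of $\Delta_\omega\hat s$ is
$$k_0\sum_{Z(\gamma)=\omega}x^\gamma(k_0)\,\xi_\gamma .$$
Sections exist through every $k_0$, and characters are linearly independent. So the Borel singularities of the sections recover every $a(\gamma)$. For $r>0$ this includes the matrix (2d) part.

**Riemann–Hilbert problems of Donaldson–Thomas theory.** Let $(\Gamma,Z,\Omega)$ be a convergent BPS structure in the sense of [Br]. This means that the support property holds and that $\sum|\Omega(\gamma)|e^{-R|Z(\gamma)|}<\infty$ for some $R$. Identify the twisted torus with $(\mathbb C^*)^n$ by choosing a quadratic refinement. The Hamiltonian fields that generate the BPS automorphisms then satisfy condition (iv) of Theorem C.

Suppose that maps $X_\ell(t)$, indexed by the non-active rays, satisfy the first two conditions of [Br, Problem 4.3]: they jump by the BPS automorphisms, and $e^{Z/t}X_\ell(t)$ tends to a fixed point of the torus as $t\to0$. For a sufficiently fine finite set of rays, the maps $e^{Z/t}X_\ell$ form a section. Theorems A and B give the following.

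**Corollary.** *For every convergent BPS structure and every such solution, the functions $e^{Z(\gamma)/t}X_{\ell,\gamma}(t)$ have a resurgent asymptotic series that does not depend on $\ell$. Each is the Borel sum of this series along $\ell$, in the sense of Theorem B.*

This covers coupled structures with dense active rays.

**The singular set cannot be taken discrete.** Take $n=4$ and $r=0$, with
$$Z(e_1)=1,\qquad Z(e_2)=i,\qquad Z(e_3)=-\sqrt2-i\sqrt3,\qquad Z(e_4)=0.$$
Let $a(e_j)=x_jx_4\,\partial/\partial x_4$ for $j=1,2,3$, and let all other $a(\gamma)$ vanish. These data are analytic.

Let $F=x^\gamma x_4$ with $\gamma\in\mathbb N^3$. By Theorem B, $\mathcal BF$ has a logarithmic singularity at $Z(e_j)$ with coefficient $\mathcal B(x_jF)\neq0$. This coefficient is a translate of the difference of two branches of $\mathcal BF$. By induction, some branch of $\mathcal Bx_4$ is singular over each nonzero point of $Z(\mathbb N^3)$. That set is dense in $\mathbb C$ by Kronecker's theorem. So the finite sets $\Omega_L$ in Theorem A cannot be replaced by one closed discrete set.
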